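\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{ctheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Sbar}{\overline{\mathcal{S}}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\Wit}{\mathsf{W}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\SO}{\mathrm{SO}}
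\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title[The Fermat quintic and the circle]{All-genus mirror symmetry for the Fermat quintic from a trivialization of the circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Trivializing the circle action in the field theory of a Calabi-Yau category produces cohomology classes on the Deligne-Mumford spaces. We prove that, for the mirror quintic threefold at the Fermat point, these are the narrow Fan-Jarvis-Ruan-Witten classes of the quintic, in every genus. The same holds for every Fermat polynomial and every admissible group. The proof rests on a rigidity theorem: Witten's class on the moduli space of $r$-spin curves, before push-forward, is determined by its degree, its behaviour at the boundary, and its three- and four-point values in genus zero.
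\end{abstract}

\maketitle

{\tiny\tableofcontents}

\section{Introduction}\label{sec:intro}

A two-dimensional topological field theory attaches a chain complex to the circle, and operations on that complex to families of smooth surfaces. Curve counting produces something slightly different, namely cohomology classes on the Deligne-Mumford spaces $\Mbar_{g,n}$ of nodal curves. The difference lies in the rotations of the circle, since a node is a neck whose twisting angle has been forgotten. The following results make this precise.

\begin{ctheorem}[Drummond-Cole~\cite{DC}, Oancea-Vaintrob~\cite{OV}, Deshmukh~\cite{Des}]
Homotopically trivializing the circle turns the framed little discs into the genus zero Deligne-Mumford operad, the operad of framed surfaces into the operad of tree-like stable curves, and the input-output properad of framed surfaces into the Deligne-Mumford properad.
\end{ctheorem}

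A smooth and proper Calabi-Yau category $\cC$ determines a field theory whose value on the circle is its Hochschild complex. A trivialization of the circle action therefore gives classes
\[
\Omega^\cC_{g,n}:\HH_*(\cC)^{\otimes n}\to H^*(\Mbar_{g,n}),
\]
whose construction is given in \S\ref{sec:tft}. The reason for wanting them is Kontsevich's prediction that they count curves on the mirror of $\cC$~\cite{Kon,KS}. In this paper we prove the prediction, in every genus, for the Fermat quintic threefold in its Landau-Ginzburg phase.

Let $F=x_1^{r_1}+\dots+x_N^{r_N}$, with $r_i\ge3$. A subgroup $G\subset\prod_i\mu_{r_i}$ is \emph{admissible} if it contains $\mathsf j=(e^{2\pi \sqrt{-1}/r_i})_i$. The group $\prod_i\mu_{r_i}$ is its own Pontryagin dual, and we write $G^T$ for the annihilator of $G$. An element $\gamma\in G$ is \emph{narrow} if
\[
\gamma=\big(e^{2\pi \sqrt{-1}(a_i+1)/r_i}\big)_i\qquad\text{with}\qquad 0\le a_i\le r_i-2 .
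\]
We then put $x^\gamma=\prod_i x_i^{a_i}$. Fan, Jarvis and Ruan~\cite{FJR} attach to narrow elements $\gamma_1,\dots,\gamma_n$ a curve counting class $\Lambda^{F,G}_{g,n}(\gamma_1,\dots,\gamma_n)\in H^*(\Mbar_{g,n})$, see \S\ref{sec:FJRW}.

The mirror of $(F,G)$ is the $2$-periodic category of $G^T$-equivariant matrix factorizations
\[
\cC=\MF(F+y_1^2+\dots+y_N^2,\,G^T).
\]
The group acts trivially on the variables $y_i$, which only serve to make the Calabi-Yau dimension even. By Kn\"orrer periodicity they amount to tensoring with a Clifford algebra when $N$ is odd; compare~\cite[Appendix~B]{AT}. The untwisted sector of $\HH_*(\cC)$ is spanned by the forms $x^\gamma\,dx\,dy$ with $\gamma$ narrow. The grading of $F$ singles out a Calabi-Yau structure on $\cC$, up to a scalar, and a trivialization of the circle action (\S\S\ref{sec:xr}--\ref{sec:proof_main}). Our main result is the following.

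\begin{theorem}\label{thm:main}
Let $F$ be a Fermat polynomial and $G$ an admissible group. For a suitable scaling of the Calabi-Yau structure, and suitable nonzero multiples $\phi_\gamma$ of the forms $x^\gamma\,dx\,dy$, we have
\[
\Omega^\cC_{g,n}(\phi_{\gamma_1},\dots,\phi_{\gamma_n})=\Lambda^{F,G}_{g,n}(\gamma_1,\dots,\gamma_n)\quad\text{in } H^*(\Mbar_{g,n};\C)
\]
for all $g,n$ with $2g-2+n>0$ and all narrow $\gamma_1,\dots,\gamma_n\in G$.
\end{theorem}

Take $F=x_1^5+\dots+x_5^5$ and $G=\langle\mathsf j\rangle$. By Orlov's theorem and the McKay correspondence~\cite{Orl,BFK,BKR}, $\MF(F,G^T)$ is the $2$-periodic derived category of the mirror quintic at the Fermat point, that is, of a crepant resolution of $\{F=0\}/(\Z/5)^3$.

\begin{corollary}\label{cor:quintic}
The narrow Fan-Jarvis-Ruan-Witten invariants of the quintic, in all genera and with arbitrary descendants, equal the categorical invariants of the mirror quintic at the Fermat point. The state $\mathsf j^{k+1}$ corresponds to the monomial $(x_1\cdots x_5)^k$, for $0\le k\le3$. \qed
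\end{corollary}

The main new ingredient is a statement about moduli of curves which does not mention categories. Witten's class $\Wit^r_{g,\ba}$ lives on the moduli space $\Sbar_{g,\ba}$ of stable $r$-spin curves and has complex degree
\begin{equation}\label{eq:D}
D=\frac{(r-2)(g-1)+a_1+\dots+a_n}{r}.
\end{equation}
An \emph{$r$-spin theory} is a system of classes on these spaces which has the same degrees, the same three-point values, and obeys the same rules at the boundary (Definition~\ref{def:theory}). We denote by $\kappa(c)\in\C$ one four-point value of such a theory in genus zero, normalized so that $\kappa(\Wit^r)=1$.

\begin{theorem}[Rigidity Theorem]\label{thm:rigid}
Let $r\ge3$. Every $r$-spin theory $c$ satisfies
\[
c_{g,\ba}=\kappa(c)^{D}\,\Wit^r_{g,\ba}\quad\text{in } H^{2D}(\Sbar_{g,\ba};\C)
\]
for all $g$ and $\ba$.
\end{theorem}

The invariants of the quintic are integrals of products of five $5$-spin classes. Thus the Rigidity Theorem shows that, in all genera, they are determined by the boundary rules and by the genus zero theory of the polynomial $x^5$.

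{\bf Motivation, history of the problem and state of the art.}
Deducing enumerative mirror symmetry from homological mirror symmetry requires invariants of categories, and then a proof that they are the expected ones. Costello~\cite{Cos} and C\u ald\u araru-Tu~\cite{CT} defined numerical invariants, and the theorem quoted above underlies the construction of classes. The expected answers have been confirmed for the ground field~\cite{Tu}, in low genus for $A_n$ singularities~\cite{CLT}, and for a genus one invariant of the elliptic curve~\cite{CTell}. See~\cite{AT} for further examples and conjectures, and~\cite{HH} for recent progress on the symplectic side. We know of no earlier identification in higher genus for a compact Calabi-Yau threefold.

Landau-Ginzburg mirror symmetry in all genera was proved by He, Li, Shen and Webb~\cite{HLSW} when $G$ is the maximal group. Their proof uses Teleman's classification of semisimple theories~\cite{Tel}. The theory of the quintic with $G=\langle\mathsf j\rangle$ is nowhere semisimple. Its mirror theorem, with a Hodge-theoretic B-model, is due to Chiodo-Ruan~\cite{CR} in genus zero and to Guo-Ross~\cite{GR} in genus one. For the Gromov-Witten theory of the quintic, the structure theorems of~\cite{CGL,GJR} determine each higher genus up to finitely many constants.

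Axioms for Witten's class were formulated by Jarvis, Kimura and Vaintrob~\cite{JKV}. Pandharipande, Pixton and Zvonkine~\cite{PPZ} deduced from Teleman's theorem that the \emph{push-forward} of the class to $\Mbar_{g,n}$ is determined by genus zero. This does not suffice for the quintic, where the classes must be multiplied before they are pushed forward. The Rigidity Theorem determines the class itself, and does not use Teleman's theorem.

Our proof borrows two ideas. The use of Harer's vanishing theorem to detect a class on the boundary is due to Arbarello and Cornalba~\cite{AC}. Spin curves with colliding marked points appear in the wall-crossing work of Ross-Ruan~\cite{RR} and Zhou~\cite{Zho}.

{\bf Sketch of the proof.}
Consider the difference of two $r$-spin theories in the lowest genus and weight where it might not vanish. It descends to a moduli space in which the marked points may collide, and it vanishes there at all nodes except possibly the Ramond ones. A count of degrees shows that the Ramond strata cannot support it. Being zero on the boundary, it then has compact support on the moduli space of smooth curves, and its degree is too small for that.

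On the categorical side, the category of $\mu_r$-equivariant matrix factorizations of $x^r$ defines a field theory on $r$-spin surfaces. We trivialize its circle actions and check that the resulting classes form an $r$-spin theory with $\kappa\neq0$. By rigidity they are Witten's classes. The field theory of $\cC$ is obtained from these by taking a tensor product and summing over spin structures. The same two operations produce $\Lambda^{F,G}$ from Witten's classes.

{\bf Foundations and scope.}
The categorical part uses two general results on extended field theories in dimension two: the cobordism hypothesis and the finite path integral. They are stated as Theorems~\ref{thm:CH} and~\ref{thm:sum}. Their published proofs are outlines, and we take them as known. The Rigidity Theorem is independent of both. We do not treat the broad sectors or the passage from the Landau-Ginzburg phase to Gromov-Witten theory. Nor do we compare the integrals of $\Omega^\cC$ with the chain-level formulas of~\cite{CT}.

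{\bf Structure of paper.}
In \S\ref{sec:spin} we recall spin curves, and in \S\ref{sec:rigid} we prove the Rigidity Theorem, first in genus zero and then in arbitrary genus. These two sections can be read on their own. In \S\ref{sec:tft} we extend field theories to the Deligne-Mumford spaces. We treat the polynomial $x^r$ in \S\ref{sec:xr} and prove Theorem~\ref{thm:main} in \S\ref{sec:proof_main}.

\section{Spin curves and Witten's class}\label{sec:spin}

Cohomology has complex coefficients. Moduli spaces are taken to be coarse, except when they carry local systems or universal curves. They have quotient singularities. In particular, pull-back along a surjective morphism between projective ones is injective.

\subsection{A brief reminder on spin curves}
Fix $r\ge3$. A \emph{type} is a tuple $\ba=(a_1,\dots,a_n)$ with $0\le a_i\le r-2$, and its \emph{weight} is $|\ba|=\sum a_i$. Suppose that $2g-2+n>0$ and that the number $D$ in~\eqref{eq:D} is an integer. The line bundles $L$ with
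\[
L^{\otimes r}\cong\omega_C\big(-\textstyle\sum_i a_ip_i\big)
\]
form a covering of $\cM_{g,n}$. The normalization of $\Mbar_{g,n}$ in this covering is the space $\Sbar_{g,\ba}$ of stable $r$-spin curves~\cite{JKV}. Locally it is obtained by extracting roots of the smoothing parameters of the nodes. In genus zero it equals $\Mbar_{0,n}$.

There are two kinds of nodes.
\begin{itemize}
\item At a \emph{Neveu-Schwarz (NS) node}, the limit of $L$ is the direct image of a spin structure on the partial normalization. The two branches have types $b$ and $r-2-b$, for some $0\le b\le r-2$.
\item At a \emph{Ramond node}, the limit of $L$ is locally free. It is obtained from a line bundle on the partial normalization by identifying two fibres. The group $\mu_r$ acts by changing this identification, and acts trivially if the node is separating.
\end{itemize}
The covering is unramified at curves all of whose nodes are Ramond. A rational tail carrying points of total weight $k$ is attached by a Ramond node if $k\equiv r-1 \pmod r$. Otherwise it is attached at a point of type $k\bmod r$.

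Boundary divisors and strata are always understood to be normalized, with their nodes and branches labelled.

\begin{definition}\label{def:theory}
An \emph{$r$-spin theory} is a system of classes $c_{g,\ba}\in H^{2D}(\Sbar_{g,\ba})$, equivariant for permutations of the marked points, with the following properties.
\begin{itemize}
\item[(N)] If $n=3$ and $|\ba|=r-2$, then $c_{0,\ba}=1$.
\item[(NS)] The restriction of $c_{g,\ba}$ to an NS divisor is the pull-back of the class of the partial normalization. For a separating node this means the exterior product of the two classes.
\item[(R)] The restriction of $c_{g,\ba}$ to a Ramond divisor has average zero under $\mu_r$. In particular it vanishes if the node is separating.
\end{itemize}
We put $\kappa(c)=r\int_{\Mbar_{0,4}}c_{0,(1,1,r-2,r-2)}$.
\end{definition}

No unit axiom is imposed. Witten's class $\Wit^r$, constructed by Polishchuk and Vaintrob~\cite{PV}, is an $r$-spin theory with $\kappa=1$. Indeed, in genus zero it is the Euler class of $(R^1\pi_*L)^\vee$, which gives (N) and the value of $\kappa$. It depends only on $R\pi_*L$ and on the form induced by $L^{\otimes r}\to\omega$, which gives (NS). Property (R) combines the cutting and vanishing axioms of~\cite{JKV}, proved in~\cite{Pol}. Since $D$ is additive at NS nodes, $s^D\Wit^r$ is an $r$-spin theory with $\kappa=s$ for every $s\in\C$.

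\subsection{Two vanishing results}

\begin{lemma}[{Deligne~\cite[\S8.2]{Del}}]\label{lem:deligne}
Let $X$ be a projective variety with quotient singularities, let $Z\subset X$ be closed, and let $\widetilde Z\to Z$ be a surjective morphism from a projective variety. A class in $H^j(X)$ which vanishes on $\widetilde Z$ vanishes on $Z$. Hence it comes from $H^j_c(X\setminus Z)$. \qed
\end{lemma}

For $m\ge1$ and $2g-2+m+l>0$, let $\cM_{g,m|l}$ be the moduli stack of smooth genus $g$ curves with $m$ distinct points and $l$ further points. The latter may meet each other, but not the first $m$. In genus zero we assume $m\ge2$. Put $\epsilon(g)=1$ if $g=0$, and $\epsilon(g)=0$ otherwise.

\begin{lemma}\label{lem:harer}
For every complex local system $\mathbb V$ we have
\begin{align*}
H^j_c(\cM_g;\mathbb V)&=0\quad\text{for } j<2g-1\quad (g\ge2),\\
H^j_c(\cM_{g,m|l};\mathbb V)&=0\quad\text{for } j<2g-2+m+l-\epsilon(g).
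\end{align*}
For a local system on a product of such stacks, the bounds add up.
\end{lemma}

\begin{proof}
By Harer's theorem~\cite{Har}, the mapping class group has virtual cohomological dimension $4g-5$ if $m=0$, and $4g-4+m$ if $g,m\ge1$. In genus zero this dimension is $m-3$. Poincar\'e duality gives the statement for $l=0$. Each further point contributes a fibre which is an affine curve, and so raises the bound by one. In the remaining case $\cM_{0,2|l}=(\C^\times)^{l-1}$. Products are handled by the Leray spectral sequence.
\end{proof}

\subsection{The classes of Fan, Jarvis and Ruan}\label{sec:FJRW}
Let $\Spin_r\to\SO(2)$ be the connected $r$-fold cover. Given $(F,G)$, let $\Gamma_G\subset U(1)^N$ be generated by $G$ and by the elements $(e^{\sqrt{-1}\,t/r_i})_i$, $t\in\mathbb R$. The character $z\mapsto z_i^{r_i}$ of $\Gamma_G$ does not depend on $i$. It gives an extension
\[
1\to G\to\Gamma_G\to\SO(2)\to1,
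\]
with homomorphisms $\Gamma_G\to\Spin_{r_i}$ over $\SO(2)$.

A $\Gamma_G$-structure on a punctured surface has a type $\gamma_j\in G$ at each puncture. The type of a structure that extends over the puncture is $\mathsf j$. Isomorphism classes of structures of type $\bg=(\gamma_1,\dots,\gamma_n)$ form a covering of $\cM_{g,n}$, which is empty or has $|G|^{2g}$ sheets. Let $\Sbar^G_{g,\bg}$ be the normalization of $\Mbar_{g,n}$ in it. Let
\[
\tr:H^*(\Sbar^G_{g,\bg})\to H^*(\Mbar_{g,n})
\]
be the transfer, that is, the sum over the sheets.

If all $\gamma_j$ are narrow, $\Sbar^G_{g,\bg}$ maps to a space of $r_i$-spin curves for each $i$, and
\begin{equation}\label{eq:FJRW}
\Lambda^{F,G}_{g,n}(\bg)=|G|^{-g}\,\tr\big(\Wit^{r_1}\cdots\Wit^{r_N}\big).
\end{equation}
This is the class of~\cite{FJR}, by the comparison theorem of Chang, Li and Li~\cite{CLL}. Other sign conventions change $\Wit^r$ by $(-1)^D$, which the scalings in Theorem~\ref{thm:main} absorb.

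\section{Proof of the Rigidity Theorem}\label{sec:rigid}

Let $c$ and $c'$ be $r$-spin theories with $\kappa(c)=\kappa(c')$, and put $\delta=c-c'$. We must show that $\delta=0$.

\subsection{Genus zero}
This case is essentially known~\cite{JKV,PPZ}. We only need to account for the missing unit axiom.

\begin{lemma}\label{lem:g0}
We have $\delta_{0,\ba}=0$ for all $\ba$.
\end{lemma}

\begin{proof}
The classes $c_{0,\ba}$ form a genus zero cohomological field theory on a space with basis $e_0,\dots,e_{r-2}$. The pairing is $(e_a,e_b)=1$ for $a+b=r-2$ and zero otherwise. The product is $e_ae_b=e_{a+b}$, or zero if $a+b>r-2$. The potential is homogeneous when the coordinate $t_a$ has weight $1-a/r>0$.

The formal family of algebras defined by the potential is unital at the origin. So it has a unique unit $\sum_af_a(t)e_a$, and $f_a$ is homogeneous of weight $-a/r$. The unit is therefore $e_0$. Hence the correlators with $n\ge4$ which contain $e_0$ vanish.

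The algebra is generated by $e_1$. The reconstruction argument of~\cite{KM} then reduces all correlators, by the WDVV equations, to those of types $(1,\dots,1,a,b)$. For $n\ge4$ the condition $D=n-3$ leaves only $(1,1,r-2,r-2)$. Thus $c$ and $c'$ have the same genus zero correlators. The homology of $\Mbar_{0,n}$ is spanned by strata, so they have the same classes.
\end{proof}

\subsection{Letting the marked points collide}
We argue by induction, first on $g$ and then on the weight. Let $g\ge1$ and $w\ge0$. Assume that $\delta$ vanishes in genus less than $g$, and in genus $g$ for weights less than $w$.

By the axioms, $\delta_{g,\ba}$ vanishes on all boundary divisors except possibly those of the following two kinds:
\begin{itemize}
\item NS rational tails, on which it restricts to an exterior product $c_0\boxtimes\delta_g$;
\item non-separating Ramond divisors, on which it has average zero.
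\end{itemize}
If some $a_i=b\ge2$, replace $p_i$ by a rational tail carrying $b$ points of type $1$. The class of this tail has degree zero, and it equals $1$ by (N) and (NS). So $\delta_{g,\ba}$ is the restriction of a class of the same weight with fewer entries $\ge2$. We may thus assume that $\ba$ consists of $w$ ones and some zeros. Write
\begin{equation}\label{eq:t}
w=2g-2+rt,\qquad\text{so that}\qquad D=g-1+t,\quad t\in\Z .
\end{equation}

\begin{lemma}\label{lem:g1}
If $g=1$ and $w=0$, then $\delta_{g,\ba}=0$.
\end{lemma}

\begin{proof}
Here $\delta_{g,\ba}$ is a locally constant function on a space of genus one curves with an $r$-torsion line bundle $L$. If $L$ is nontrivial, it has nontrivial holonomy along some simple loop. Pinching that loop gives an NS node, so $\delta=0$ at $L$. An irreducible nodal curve carries $r$ Ramond spin structures. One is the limit of the trivial bundle, and the others are limits of nontrivial ones. By (R), $\delta$ also vanishes at the trivial bundle.
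\end{proof}

From now on we exclude this case. So $t\ge1$ if $g=1$.

Consider Hassett's moduli space~\cite{Has} of genus $g$ curves with $n$ points of very small weight. The points lie in the smooth locus and may coincide. There are no rational tails, and every rational component with only two nodes carries a marked point. Let $\Ybar$ be the normalization of this space in the covering of $r$-th roots of $\omega(-\sum a_ip_i)$. For a set $I$ of marked points, let $Z_I\subset\Ybar$ be the locus where they coincide.

The reduction map from $\Mbar_{g,n}$ to Hassett's space blows up the diagonals with $|I|\ge3$, in order of decreasing $|I|$. The diagonals are transverse to the boundary, and the covering is ramified only along the boundary. So the induced map
\[
b:\Sbar_{g,\ba}\to\Ybar
\]
is, in orbifold charts, the corresponding sequence of blow-ups along smooth centres.

\begin{lemma}\label{lem:descent}
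There is a class $\bar\delta\in H^{2D}(\Ybar)$ with $b^*\bar\delta=\delta_{g,\ba}$. It has the following properties.
\begin{enumerate}
\item It vanishes on $Z_I$ whenever $I$ consists of $r-1$ points of type $1$.
\item It vanishes on the boundary divisors of $\Ybar$ whose node is NS or separating.
\item It has average zero on the non-separating Ramond divisors.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta_I=\Mbar_{0,|I|+1}\times\Sbar'$ be the divisor of curves with a rational tail carrying the points of $I$. Let $k$ be the total weight of these points.

If $k\le r-2$, the class of the tail has degree zero, so $\delta|_{\Delta_I}$ is pulled back from $\Sbar'$. If $k\ge r-1$, then $\delta|_{\Delta_I}=0$. Indeed, either the node is Ramond, or the genus $g$ component has weight less than $w$. In all cases $\delta|_{\Delta_I}$ is pulled back from $\Sbar'$.

We now descend through the blow-ups, starting from the last. By the blow-up formula, a class descends if its restriction to the exceptional divisor $E$ is pulled back from the centre $Z$. Here $E\to Z$ is a projective bundle. For the appropriate $I$ there are surjections $\Sbar'\to Z$ and $\Delta_I\to E\times_Z\Sbar'$.

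Write the restriction to $E$ as $\sum_j\zeta^jx_j$, where $\zeta$ is the relative hyperplane class and $x_j\in H^*(Z)$. Its pull-back to $\Delta_I$ comes from $\Sbar'$. Pull-back along the two surjections is injective, so $x_j=0$ for $j>0$. This proves the existence of $\bar\delta$.

Properties (1)--(3) can be checked on the corresponding divisors of $\Sbar_{g,\ba}$, which surject onto the loci in question. For (2), note that both sides of a separating node in $\Ybar$ have positive genus.
\end{proof}

For a smooth curve $C$ of genus $g\ge2$, let $Y_C$ be the space of choices of marked points and of a spin structure on $C$. It is a covering of $C^n$ and maps to $\Ybar$.

\begin{lemma}\label{lem:fibre}
If $g\ge2$, then $\bar\delta$ vanishes on every $Y_C$.
\end{lemma}

\begin{proof}
The fibre of the proper map $\Ybar\to\Mbar_g$ over a curve with a separating node lies in the union of the separating divisors. By Lemmas~\ref{lem:deligne} and~\ref{lem:descent}, $\bar\delta$ vanishes on this fibre. Hence it vanishes on a neighbourhood of the fibre, and so on some $Y_C$. The restrictions of $\bar\delta$ to the spaces $Y_C$ form a flat section of a local system on the connected stack $\cM_g$.
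\end{proof}

\subsection{The Ramond strata}
The axioms do not express the class at a Ramond node through classes of lower genus. The next result shows that this information is not needed.

\begin{proposition}\label{prop:boundary}
The class $\bar\delta$ vanishes on the boundary of $\Ybar$.
\end{proposition}

\begin{proof}
Let $T$ be a dual graph with at least one edge, together with the types of its nodes. Let $\Ybar_T$ be the corresponding closed stratum and $Y_T$ its interior. We show that $\bar\delta$ vanishes on $\Ybar_T$, by descending induction on the number of edges. The proposition then follows from Lemma~\ref{lem:deligne}.

By Lemma~\ref{lem:descent}(2), we may assume that all edges are Ramond and non-separating. One copy of $\mu_r$ for each edge acts on $\Ybar_T$. Call \emph{twisted} the sum of the isotypic components on which each of these copies acts by a nontrivial character. By Lemma~\ref{lem:descent}(3), the restriction of $\bar\delta$ is twisted. By induction and Lemma~\ref{lem:deligne}, it comes from a twisted class
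\[
\tilde\delta\in H^{2D}_c(Y_T).
\]

\smallskip
{\it Step~1. We count degrees.}
Let the vertex $v$ have genus $g_v$ and $m_v\ge1$ half-edges. Let it carry $w_v$ points of type $1$ and $z_v$ points of type $0$. Put $k_v=2g_v-2+m_v\ge0$. Then $\sum k_v=2g-2$, so
\[
2D=\sum_v\frac{(r-2)k_v+2w_v}{r}.
\]
The space $Y_T$ is a finite covering of $\prod_v\cM_{g_v,m_v|w_v+z_v}$. By Lemma~\ref{lem:harer}, $H_c^j(Y_T)=0$ for $j<2D+\sum_ve_v$, where
\[
e_v=\frac{2k_v+(r-2)w_v}{r}+z_v-\epsilon(g_v).
\]
All nodes are Ramond, so $w_v\equiv k_v\pmod r$. The fraction is therefore a nonnegative integer. It vanishes only if $k_v=w_v=0$, and then $z_v\ge1$ by stability. Hence $e_v\ge0$ for all $v$, and $\tilde\delta=0$ as soon as one $e_v$ is positive.

We may thus assume that all $e_v$ vanish. Then all $g_v$ are zero, and
\[
(k_v,w_v,z_v)=(1,1,0),\quad(0,0,1),\quad\text{or}\quad(0,3,0),
\]
the last case occurring only for $r=3$.

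\smallskip
{\it Step~2. We describe the remaining strata.}
Every component is now rational with at most three nodes, so the underlying nodal curve $C_0$ has no moduli. On each component with two nodes we fix the position of one marked point, which removes the automorphisms. All other marked points have type $1$. Thus $Y_T$ is a covering of a product of punctured spheres, with one factor for each moving point. The punctures are the branches of the nodes.

This covering is a torsor under the group of $r$-torsion line bundles on $C_0$. Moving a point once around a puncture changes the spin structure by a generator of the group $\mu_r$ of that node. So the twisted cohomology of $Y_T$ is a sum of cohomologies of exterior products of rank one local systems, each with nontrivial monodromy around every puncture.

For such a local system on a punctured sphere, the map $H^*_c\to H^*$ is an isomorphism. Both sides vanish if there are only two punctures. Hence $\tilde\delta=0$ if a vertex $(0,3,0)$ occurs. This settles the case $g=1$, where all $k_v$ vanish and $w>0$. For $g\ge2$, it is enough to show that the ordinary restriction of $\bar\delta$ to $Y_T$ is zero.

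\smallskip
{\it Step~3. We move cycles into a smooth fibre.}
On a compact cycle in $Y_T$, the marked points stay outside a fixed neighbourhood of the nodes of $C_0$. Smooth all the nodes inside that neighbourhood, along one fixed path of smoothing parameters. This moves the configurations of points to a single smooth curve $C$. The spin structures follow continuously, since the covering is unramified at Ramond nodes. The cycle is therefore homologous in $\Ybar$ to a cycle in $Y_C$. By Lemma~\ref{lem:fibre}, $\bar\delta$ vanishes on it.
\end{proof}

\subsection{Smooth curves}

\begin{proof}[Proof of the Rigidity Theorem~\ref{thm:rigid}]
It remains to show that $\bar\delta=0$. Let $Y\subset\Ybar$ be the locus of smooth curves. By Proposition~\ref{prop:boundary}, $\bar\delta$ comes from $H^{2D}_c(Y)$. Recall the integer $t$ from~\eqref{eq:t}.

Suppose first that $t\le0$. Then $g\ge2$ and $2D\le2g-2$. The space $Y$ is a fibre bundle over $\cM_g$, so $H_c^{2D}(Y)=0$ by Lemma~\ref{lem:harer}.

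Suppose now that $t\ge1$, so that $w\ge r$. Let $\pi:\Ybar^+\to\Ybar$ be the universal curve, and denote the extra point by $p$. The map $\pi$ has a section, so $\pi^*$ is injective. Let $U\subset\Ybar^+$ be the open set where the curve is smooth and at most $r-2$ points of type $1$ coincide with $p$.

The complement of $U$ maps into the union of the boundary and of the loci $Z_I$ of Lemma~\ref{lem:descent}(1). By Lemma~\ref{lem:deligne}, $\bar\delta$ vanishes on this union. So $\pi^*\bar\delta$ comes from $H_c^{2D}(U)$.

Stratify $U$ according to the set of points of type $1$ which equal $p$. Each stratum is a fibre bundle over some $\cM_{g,1|l}$ with $l\ge w-r+2$. The fibres record the points of type $0$ and the spin structure. By Lemma~\ref{lem:harer},
\[
H^j_c(U)=0\qquad\text{for }j<2g+1+w-r .
\]
Finally,
\[
(2g+1+w-r)-2D=2g+1+(r-2)t-r\ge2g-1>0 .
\]
Hence $\bar\delta=0$, which completes the induction. Taking $c'=\kappa(c)^D\Wit^r$ gives the theorem.
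\end{proof}

\section{Field theories and the trivialization of the circle}\label{sec:tft}

For oriented theories, the extension to nodal curves goes back to~\cite{KS,DC,OV,Des,Tu}. We need it for spin structures, together with its behaviour under products and finite sums. We therefore give a construction in which these properties are visible.

\subsection{Extended field theories}
Let $K=\C[\beta^{\pm1}]$, with $\beta$ in homological degree $2$. By a $2$-periodic category we mean a $K$-linear dg category, up to Morita equivalence. These form a symmetric monoidal $(\infty,2)$-category whose morphisms are bimodules. Let $\cX$ be the space of smooth and proper ones. The group $\SO(2)$ acts on $\cX$, and the generator of $\pi_1\SO(2)$ acts by the Serre functor $\mathbb S$.

Let $1\to G\to\Gamma\to\SO(2)\to1$ be an extension of compact abelian groups with $G$ finite. A \emph{$\Gamma$-theory} is a fully extended field theory on bordisms of dimension at most two with $\Gamma$-structure, valued in $2$-periodic categories.

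\begin{theorem}[{Lurie~\cite[Theorem~2.4.26 and \S4.2]{Lur}}]\label{thm:CH}
Evaluation on a point identifies the space of $\Gamma$-theories with the space of homotopy fixed points $\cX^{h\Gamma}$.
\end{theorem}

For $\Gamma=\SO(2)$, a fixed point structure is a \emph{Calabi-Yau structure}. If $Z(\pt)=\cA$, then the values of $Z$ on the framed circles are the twisted Hochschild cochain complexes $\HH^*(\cA,\mathbb S^{-a})$, $a\in\Z$. The bounding circle has $a=0$. Pairs of pants act by the cup product, and give $\HH^*(\cA)$ its usual $E_2$-structure. A Calabi-Yau structure identifies $\HH^*(\cA)$ with $\HH_*(\cA)$.

\begin{theorem}[{Freed-Hopkins-Lurie-Teleman~\cite[\S\S3,\,8]{FHLT}, see also~\cite[\S3.2]{Lur}}]\label{thm:sum}
A $\Gamma$-theory $Z$ determines, naturally in $Z$, an oriented theory $Z_G$. Its value on a point is the category $Z(\pt)_G$ of homotopy coinvariants. Its value on a closed $1$-manifold is the colimit of the values of $Z$ over the groupoid of $\Gamma$-structures. A surface acts by the sum of the operations of $Z$ over its $\Gamma$-structures, weighted by the inverse orders of their automorphism groups.
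\end{theorem}

For the summation on closed $1$-manifolds and surfaces, see also Harpaz~\cite{Harp}.

\subsection{Trivializations}
Let $\Bord^\Gamma$ be the $\infty$-category of closed $1$-manifolds and bordisms with $\Gamma$-structure. Let $\cP^\Gamma$ be the subcategory with the same objects, whose morphisms are the unions of annuli having one input and one output, or two outputs. Let $q:\cP^\Gamma\to h\cP^\Gamma$ be the functor to its homotopy category.

\begin{definition}
A \emph{trivialization} of a $\Gamma$-theory $Z$ consists of a symmetric monoidal functor $\overline Z$ from $h\cP^\Gamma$ to $K$-modules, and a symmetric monoidal equivalence $Z|_{\cP^\Gamma}\simeq\overline Z\circ q$.
\end{definition}

The components of the mapping spaces of $\cP^{\SO(2)}$ are tori of rotations. So in the oriented case this is a trivialization of the circle action on $Z(S^1)$ which is compatible with the copairing. In particular it splits the noncommutative Hodge filtration.

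Let $X(S)\subset\Bord^\Gamma(S,\emptyset)$ be the space of surfaces all of whose components have negative Euler characteristic. This is a presheaf on $\cP^\Gamma$, and $Z$ gives a map $X\to\mathrm{Map}(Z(-),K)$. Given a trivialization, we obtain by adjunction a map from the left Kan extension,
\begin{equation}\label{eq:Kan}
q_!X\longrightarrow\mathrm{Map}(\overline Z(-),K).
\end{equation}
Explicitly, $q_!X(S)$ is the classifying space of the category $\cE^\Gamma(S)$ of triples
\[
(S',\varphi,\Sigma),\qquad \varphi\in h\cP^\Gamma(S,S'),\quad\Sigma\in X(S').
\]
Such a triple is a nodal surface. Its normalization is $\Sigma$, and its nodes are the pairs of circles matched by $\varphi$. The map~\eqref{eq:Kan} sends it to $Z(\Sigma)\circ\overline Z(\varphi)$.

Let $S$ consist of $n$ circles of types $\bg=(\gamma_1,\dots,\gamma_n)$. The group $G$ acts on each circle by deck transformations. Let $\cE^\Gamma_g(S)$ be the part of $\cE^\Gamma(S)$ where the nodal surface is connected of genus $g$. Define $\Sbar^\Gamma_{g,\bg}$ as in \S\ref{sec:FJRW}.

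\begin{lemma}\label{lem:CL}
There is a natural isomorphism $H^*(\cE^\Gamma_g(S))^{G^n}\cong H^*(\Sbar^\Gamma_{g,\bg})$.
\end{lemma}

\begin{proof}
Suppose first that $G=1$, and write $\cE$ for the resulting category. Its objects are the stable pointed nodal surfaces. A morphism cuts along disjoint simple closed curves and declares them to be new nodes. Diffeomorphism groups of stable surfaces have contractible components. So $\cE$ is equivalent to the ordinary category of stable curves of Charney and Lee~\cite{CL,EG}. Up to the direction of arrows, this is the exit path category of the stack $\Mbar_{g,n}$~\cite{OJ}. It therefore computes the cohomology of every sheaf which is constructible for the boundary stratification.

In general, $\Gamma$-structures can be restricted along a cut, so $\cE^\Gamma_g(S)\to\cE$ is a cocartesian fibration. Its fibre over a nodal curve $C$ is a groupoid with finite automorphism groups. Modulo $G^n$, the isomorphism classes in this fibre are the $\Gamma$-structures on a smoothing of $C$, up to Dehn twists about the vanishing cycles. These form the fibre $\Theta(C)$ of $\Sbar^\Gamma_{g,\bg}\to\Mbar_{g,n}$. Both sides are thus the cohomology of the constructible sheaf $C\mapsto\C^{\Theta(C)}$.
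\end{proof}

Given $G$-invariant homology classes $v_j$ of $Z(S^1_{\gamma_j})$, the map~\eqref{eq:Kan} now defines
\[
\Omega^Z_g(v_1,\dots,v_n)\in H^*(\Sbar^\Gamma_{g,\bg})\otimes K .
\]
For a Calabi-Yau category $\cC$ with a trivialization, setting $\beta=1$ gives the classes $\Omega^\cC_{g,n}$ of the Introduction.

\begin{proposition}\label{prop:props}
The construction has the following properties.
\begin{enumerate}
\item {\sc (gluing).} On a boundary divisor, $\Omega^Z$ is obtained from the classes of the partial normalization. One inserts at the two branches the copairing that $Z$ assigns to the annulus describing the gluing. For an oriented theory, the $E_2$-action on $Z(S^1)$ factors through the operad of the spaces $\Mbar_{0,n+1}$, acting by~\eqref{eq:Kan}.
\item {\sc (products).} Given homomorphisms $\Gamma\to\Gamma_i$ over $\SO(2)$ and trivialized $\Gamma_i$-theories $Z_i$, the classes of the $\Gamma$-theory $\bigotimes_iZ_i$ are the products of the pull-backs of the classes $\Omega^{Z_i}$.
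\item {\sc (sums).} A trivialization of $Z$ induces one of $Z_G$. If $\bar v_j$ is the image of the invariant class $v_j$ in $Z_G(S^1)$, then
\[
\Omega^{Z_G}_g(\bar v_1,\dots,\bar v_n)=|G|^{n-1}\tr\Omega^Z_g(v_1,\dots,v_n).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Disjoint union makes $X\to\mathrm{Map}(Z(-),K)$ a map of commutative algebras for Day convolution. Since $q$ is symmetric monoidal, so is $q_!$. Hence~\eqref{eq:Kan} is also a map of commutative algebras. The gluing maps of stable curves are disjoint unions followed by precomposition with annuli having two outputs. So~\eqref{eq:Kan} is coherently compatible with them. For the last assertion, turn one input into an output by means of the copairing.

(2) The tensor product theory is defined with the diagonal of $X$. Its trivialization is the tensor product of the given ones. So both sides are defined by the same map on $\cE^\Gamma(S)$.

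(3) Replace all mapping spaces by their complexes of chains, and adjoin finite sums and summands. Summation is then precomposition with a symmetric monoidal functor $\tau$ from the oriented category to the category with $\Gamma$-structures. On mapping complexes, $\tau$ is the transfer for a finite covering. It preserves $\cP$ and $X$.

Passing from $\cP$ to $h\cP$ now amounts to taking $H_0$ of the mapping complexes. So $\tau$ descends to $h\cP$, which gives the trivialization of $Z_G$. By naturality of Kan extensions, $\tau$ induces a map $\tau_!$ from chains on $\cE$ to $G^n$-coinvariant chains on $\cE^\Gamma_g(S)$. The class $\Omega^{Z_G}$ is the composite of $\Omega^Z$ with $\tau_!$.

To identify $\tau_!$, write the oriented presheaf $X$ as the colimit of the representable presheaves mapping to it. Its version with $\Gamma$-structures is the colimit of their preimages. This exhibits $\tau_!$ as the colimit over $\cE$ of a natural transformation from the constant functor $\C$ to the functor $C\mapsto\C[\Theta(C)]$. Both functors are concentrated in degree zero, and every nodal curve is obtained by cutting a smooth one. So the transformation is determined by its values at smooth curves. There it is $|G|^{n-1}$ times the sum over $\Theta(C)$, the factor being the weighted number of boundary identifications. Hence $\tau_!$ is dual to $|G|^{n-1}\tr$.
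\end{proof}

\section{The field theory of $x^r$}\label{sec:xr}

Let $f=x^r+y^2$ and $\cA_r=\MF(f,\mu_r)$, where $\mu_r$ acts on $x$. We regard $\MF(f)$ as the $K$-linear category of modules over the curved algebra $K[x,y]$ with curvature $\beta^{-1}f$. Spin theories built from matrix factorizations were studied at the level of homotopy categories by Carqueville and Szegedy~\cite{CS}. In this section we prove the following.

\begin{theorem}\label{thm:xr}
The category $\cA_r$ defines a trivialized $\Spin_r$-theory whose classes, evaluated on the monomials $x^a$, are $\kappa^D\Wit^r$ for some $\kappa\ne0$.
\end{theorem}

\subsection{The spin structure}
We use the following standard facts~\cite{Dyc,BFK}. The category $\cA_r$ is smooth and proper. The functor $\mathbb S^{-1}$ is the twist by the character of $x$, so $\mathbb S^r\simeq\mathrm{id}$. The space $V_a=\HH^*(\cA_r,\mathbb S^{-a})$ is the part of weight $a$ in
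\[
K[x]/(x^{r-1})\ \oplus\bigoplus_{\zeta\in\mu_r\setminus\{1\}}K\,\xi_\zeta .
\]
Here $\xi_\zeta$ is odd and transforms like $\partial_x$ under rescalings of $x$. Thus, for $0\le a\le r-2$, the space $V_a$ is even and free on $e_a=x^a$. The cup product is multiplication of monomials. The space $V_{r-1}$ is odd of rank $r-1$.

In particular $\HH^*(\cA_r)=K$. At the point $\cA_r$ we therefore have
\[
\pi_2\cX=\C^\times,\qquad \pi_{2j-1}\cX=0,\qquad\pi_{2j}\cX=\C\beta^{j-1}\qquad(j\ge2).
\]

Fix a real number $\lambda>1$. Let $\sigma$ be the automorphism $\beta\mapsto\lambda^r\beta$ of $K$. The substitution $x\mapsto\lambda x$, $y\mapsto\lambda^{r/2}y$ gives an equivalence $\sigma^*\cA_r\simeq\cA_r$. For $\nu\in\C^\times$, let $E_\nu$ be the oriented Euler theory. It assigns the unit category to the point and the number $\nu^{-\chi(\Sigma)}$ to a surface $\Sigma$, and it is trivial on $\cP$.

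\begin{lemma}\label{lem:spin}
There is a $\Spin_r$-theory $Z$ with $Z(\pt)=\cA_r$ such that the above equivalence extends to $\sigma^*Z\simeq E_\nu\otimes Z$ for some $\nu$. It is unique up to tensoring with an Euler theory.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:CH} we need a section of a fibration with fibre $\cX$ over $B\Spin_r\simeq\C P^\infty$, equal to $\cA_r$ at the base point. We build it cell by cell. An extension over the $2$-cell is an isomorphism $\mathbb S^r\simeq\mathrm{id}$. These form a torsor under $\C^\times$, on which the Euler theories act transitively. Choose one, and choose $\nu$ such that it is fixed by $E_\nu^{-1}\otimes\sigma^*$.

For $j\ge2$, the obstruction to extending over the $2j$-cell lies in $\pi_{2j-1}\cX=0$. The extensions form a torsor under $\C\beta^{j-1}$. The components of the spaces of partial sections are simply connected, again because the odd homotopy groups vanish. So $E_\nu^{-1}\otimes\sigma^*$ acts unambiguously on this torsor, and no $\lim^1$ term arises in the limit. The action is affine with linear part $\lambda^{r(j-1)}\ne1$. Hence there is exactly one invariant extension at each stage.
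\end{proof}

The circle of type $a$ is sent by $Z$ to $V_a$. The disc with one input gives a trace on $V_{r-2}$. It is nonzero, because the pairings of a field theory are nondegenerate. We scale $Z$ by an Euler theory so that the trace of $e_{r-2}$ is $1$. The copairing in $V_a\otimes V_{r-2-a}$ is then $e_a\otimes e_{r-2-a}$, for $0\le a\le r-2$.

The subgroup $\mu_r\subset\Spin_r$ acts on $\cA_r$ through the powers of $\mathbb S$. An action lifting these autoequivalences is unique, because $H^2(\mu_r;\C^\times)=0$ and the higher homotopy groups of $\cX$ are complex vector spaces. It is therefore the standard action by twisting with characters, whose coinvariants are $\MF(f)$. By Theorem~\ref{thm:sum},
\begin{equation}\label{eq:gauged}
\bigoplus_a(V_a)_{\mu_r}=\HH^*(\MF(f))=K[x]/(x^{r-1}).
\end{equation}
Comparing ranks and parities gives:
\begin{equation}\label{eq:deck}
\parbox{0.8\textwidth}{deck transformations act trivially on $V_0,\dots,V_{r-2}$, and have no invariants in $V_{r-1}$.}
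\end{equation}

Since $E_\nu$ is trivial on $\cP$, Lemma~\ref{lem:spin} gives a semilinear action of $\sigma$ on each $V_a$ which preserves the copairings. By naturality of~\eqref{eq:gauged}, on the even spaces it is a scalar multiple of the action of $x\mapsto\lambda x$, up to an element of $\mu_r$. Thus
\begin{equation}\label{eq:weights}
\sigma e_a=\theta u^ae_a,\qquad u^r=\lambda^r,
\end{equation}
for some $\theta,u\in\C^\times$. On $V_{r-1}$ it multiplies all the $\xi_\zeta$ by one and the same scalar.

\subsection{The trivialization}

\begin{lemma}\label{lem:triv}
The theory $Z$ has a unique $\sigma$-equivariant trivialization.
\end{lemma}

\begin{proof}
The restriction of $Z$ to $\cP^{\Spin_r}$ takes values in $\sigma$-equivariant $K$-modules. Suppose that there is a morphism $S\to S'$ in $\cP^{\Spin_r}$. Then $Z(S')$ is the tensor product of $Z(S)$ with factors $V_a\otimes V_{r-2-a}$.

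Each $V_a$ is free on generators of a single degree, on which $\sigma$ acts by a scalar, and the copairings are invariant. So $\mathrm{Hom}(Z(S),Z(S'))$ is free on $\sigma$-invariant generators of degree zero. Its odd homotopy groups vanish, and $\sigma$ acts on $\pi_{2j}$ by $\lambda^{rj}$. The space of $\sigma$-equivariant maps $Z(S)\to Z(S')$ is therefore discrete.

These discrete spaces are the morphism sets of an ordinary symmetric monoidal category, through which $Z|_{\cP^{\Spin_r}}$ factors. A functor to an ordinary category factors uniquely through the homotopy category.
\end{proof}

\begin{proposition}\label{prop:axioms}
The class $\Omega^Z_g(e_{a_1},\dots,e_{a_n})$ has the form $c_{g,\ba}\,\beta^D$, with $c_{g,\ba}\in H^{2D}(\Sbar_{g,\ba})$. The classes $c_{g,\ba}$ form an $r$-spin theory.
\end{proposition}

\begin{proof}
The class lies in $\bigoplus_jH^{2j}(\Sbar_{g,\ba})\beta^j$. By $\sigma$-equivariance and~\eqref{eq:weights}, its $j$-th component vanishes unless
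\[
\lambda^{rj}=\nu^{2g-2+n}\,\theta^n\,u^{|\ba|},
\]
after replacing $\nu$ by its inverse if necessary. Invariance of the copairing gives $\theta^2u^{r-2}=1$. The nonzero three-point values give $\nu\theta^3u^{r-2}=1$. Hence $\nu\theta=1$ and $\nu^2=u^{r-2}$. The right-hand side is therefore $u^{rD}=\lambda^{rD}$, which forces $j=D$.

Property (N) is our normalization of the trace. For the other two we use Proposition~\ref{prop:props}(1). Changing the gluing at a node applies a deck transformation to one factor of the copairing. At an NS node, by~\eqref{eq:deck}, the inserted tensor is $e_b\otimes e_{r-2-b}$ for every gluing. This is (NS). At a Ramond node, the average of the inserted tensors lies in $(V_{r-1})^{\mu_r}\otimes V_{r-1}=0$. This is (R).
\end{proof}

\subsection{The four-point value}
Discarding all classes of positive degree would preserve the axioms. So the next lemma needs an input at chain level. We use the description of the class of $\Mbar_{0,4}$ as a secondary operation; compare~\cite{DC,KMS}.

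\begin{lemma}\label{lem:kappa}
We have $\kappa(c)\ne0$.
\end{lemma}

\begin{proof}
Let $A$ be the value on the circle of the oriented theory $Z_{\mu_r}$. It is the $E_2$-algebra of Hochschild cochains of $\MF(f)$, and its homology~\eqref{eq:gauged} is even. Let $m_3$ be the ternary operation given by the fundamental class of $\Mbar_{0,4}$. By Proposition~\ref{prop:props}(3), the pairing of $m_3(x,x,x^{r-2})$ with $x^{r-2}$ is a nonzero multiple of $\kappa(c)$. So we must show that $m_3(x,x,x^{r-2})$ does not lie in the ideal $(x)$.

Let $a,b,d\in\pi_0A$ satisfy $bd=0$. Let $P\subset E_2(3)$ be the pair of pants swept out by the first disc while the other two stay fixed. Evaluation at $(a,b,d)$ gives a map $P\to\Omega^\infty A$. On the three boundary circles this map is given by the loops $[a,b]d$, $b[a,d]$ and $[a,bd]$. Fill in the first two by null-homotopies of $[a,b]$ and $[a,d]$, and the third by a null-homotopy of $bd$. Since $\pi_1A=0$, these exist and the last is unique. We obtain an element
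\[
\langle a;b,d\rangle\in\pi_2A/(b\,\pi_2A+d\,\pi_2A)
\]
which depends only on the $E_2$-structure. We compute it in two ways.

First, by Proposition~\ref{prop:props}(1) the $E_2$-action factors through the spaces $\Mbar_{0,n+1}$. The map $E_2(2)\to\Mbar_{0,3}=\pt$ gives a null-homotopy of the bracket which is linear in both arguments. It can therefore be used on all three circles. The pair of pants with its boundary circles collapsed maps to $\Mbar_{0,4}$ with degree $\pm1$. Thus $\langle a;b,d\rangle=\pm m_3(a,b,d)$.

Second, $A$ is quasi-isomorphic to the Hochschild complex of the second kind of the curved algebra $(K[x,y],\beta^{-1}f)$~\cite{Dyc,PP}. The comparison maps are restrictions to subcategories, so they preserve the brace operations. Take $a=b=x$ and $d=x^{r-2}$. These are $0$-cochains, and braces of $0$-cochains vanish. So the map on $P$ and the first two fillings contribute nothing. The product $bd=x^{r-1}$ is the differential of the $1$-cochain $\pm\beta\partial_x/r$. Hence
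\[
\langle x;x,x^{r-2}\rangle=\pm\frac\beta r\,[x,\partial_x]=\pm\frac\beta r ,
\]
which is nonzero modulo $(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xr}]
Combine Proposition~\ref{prop:axioms}, Lemma~\ref{lem:kappa} and the Rigidity Theorem~\ref{thm:rigid}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof_main}

Let $Z_i$ be the trivialized $\Spin_{r_i}$-theory of $\cA_{r_i}$, and let $\kappa_i\neq 0$ be its constant from Theorem~\ref{thm:xr}. Using the homomorphisms $\Gamma_G\to\Spin_{r_i}$, form the $\Gamma_G$-theory $Z=Z_1\otimes\dots\otimes Z_N$. By the Thom-Sebastiani equivalence~\cite{Dyc,BFK},
\[
Z(\pt)=\MF\Big(F+\sum_iy_i^2,\ \prod_i\mu_{r_i}\Big).
\]
The group $G$ acts on this category by twisting with the characters that it defines under Pontryagin duality. Taking coinvariants restricts the equivariance to the common kernel $G^T$ of these characters. So the oriented theory $Z_G$ has value $\cC$ on the point.

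By Theorem~\ref{thm:CH}, $Z_G$ is the field theory of a Calabi-Yau structure on $\cC$. By Proposition~\ref{prop:props}(3) it has a trivialization. These are the structures referred to in the Introduction. Their only ambiguity is that of Lemma~\ref{lem:spin}, which rescales the Calabi-Yau structure.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma\in G$ be narrow, with exponents $a_1,\dots,a_N$. The value of $Z$ on the circle of type $\gamma$ is free on
\[
v_\gamma=e_{a_1}\otimes\dots\otimes e_{a_N}.
\]
This vector is $G$-invariant by~\eqref{eq:deck}. Its image $\bar v_\gamma$ in $\HH_*(\cC)$ is a nonzero multiple of $x^\gamma\,dx\,dy$.

Let $\gamma_1,\dots,\gamma_n$ be narrow, and let $D_i$ be the degree of the corresponding $r_i$-spin class. Proposition~\ref{prop:props}(2),(3) and Theorem~\ref{thm:xr} give, after setting $\beta=1$,
\[
\Omega^\cC_{g,n}(\bar v_{\gamma_1},\dots,\bar v_{\gamma_n})
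=|G|^{n-1}\prod_i\kappa_i^{D_i}\cdot\tr\big(\Wit^{r_1}\cdots\Wit^{r_N}\big).
\]
Choose an $r_i$-th root of each $\kappa_i$. By~\eqref{eq:D} and~\eqref{eq:FJRW}, the right-hand side has the form
\[
\alpha^{g-1}\prod_{j=1}^n\alpha_{\gamma_j}\cdot\Lambda^{F,G}_{g,n}(\gamma_1,\dots,\gamma_n),
\]
with nonzero constants $\alpha$ and $\alpha_\gamma$ which do not depend on $g$ or $n$.

Rescaling the Calabi-Yau structure tensors the field theory with some $E_\nu$, and so multiplies $\Omega^\cC_{g,n}$ by $\nu^{2g-2+n}$. Take $\nu^2=\alpha^{-1}$ and $\phi_\gamma=(\nu\alpha_\gamma)^{-1}\bar v_\gamma$. All the constants cancel, which proves the theorem.
\end{proof}

\end{document}
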